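\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Main Theorem A}
\newtheorem*{thmB}{Main Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\sC}{\mathscr C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\am}{am}
\DeclareMathOperator{\sech}{sech}
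\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Spectral rigidity near ellipses and for generic tables]{Axis-symmetric billiard tables close to an ellipse, and generic tables without symmetry, are spectrally rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two rigidity theorems for strongly convex planar billiards (Birkhoff tables). First, a table with a single axis of symmetry which is $\sC^6$-close to an ellipse, of any eccentricity, has no nontrivial axis-symmetric deformation preserving its length spectrum. This removes the central symmetry from a theorem of Fierobe, Kaloshin and Sorrentino, and makes the smoothness independent of the eccentricity. Second, for generic tables we remove both the symmetry and the closeness to an ellipse. For $100\le r\le\infty$, a Baire generic $\sC^r$ table is determined up to isometry, among all $\sC^r$ tables, by its marked length spectrum. In particular it is rigid under arbitrary deformations. The first proof uses orbits close to the focal separatrix. The second recovers a table from the way it modulates a small perturbation of high frequency.
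\end{abstract}

\maketitle

\section{Introduction}

A \emph{Birkhoff table} is a bounded convex domain $\Omega\subset\RR^2$ whose boundary is of class $\sC^r$, $r\ge3$, and has positive curvature. A billiard orbit in $\Omega$ is a broken line with vertices on $\partial\Omega$, whose consecutive sides make equal angles with the boundary. The problem studied here is whether the lengths of the closed orbits determine the table.

We identify a table with its support function $h$ on $\TT=\RR/2\pi\ZZ$. The boundary point with outer normal $e^{i\theta}$ is $\gamma(\theta)=(h+ih')e^{i\theta}$, and the radius of curvature there is $\rho=h+h''$. We set
\[
\cB^r=\{h\in\sC^r(\TT):\rho>0\},\qquad
\cB^r(C_0)=\{h\in\cB^r:\|h\|_{\sC^r}\le C_0,\ \rho\ge1/C_0\}.
\]
Thus $\cB^r$ is the space of $\sC^r$ tables. It is a Baire space, also for $r=\infty$. The $\sC^0$ distance on it is the Hausdorff distance.

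\subsection{Length Spectra and Rigidity}

A periodic orbit has \emph{type} $(p,q)$ if it closes after $q$ reflections and $p$ turns. Throughout, $p$ and $q$ are coprime and $0<p/q\le1/2$. The \emph{marked length spectrum} $M_h$ assigns to $p/q$ the largest length of an orbit of type $(p,q)$. It carries the same information as Mather's $\beta$-function, and $M_h(1/q)$ tends to the perimeter as $q\to\infty$. The \emph{length spectrum} $\mathscr L(\Omega)$ is the set of positive integer multiples of the perimeter and of the lengths of all periodic orbits.

\medskip
\textbf{Question 1 (Determination).} \textit{Does the marked length spectrum determine a Birkhoff table up to isometry?}

\begin{definition}
A \emph{deformation} of $\Omega_0$ is a family of tables $(\Omega_\tau)$, indexed by an interval containing $0$, such that $\tau\mapsto h_\tau$ is continuous into $\sC^0$. It is \emph{regular} if $\tau\mapsto h_\tau$ is continuous into $\sC^6$ and continuously differentiable into $\sC^2$. It is \emph{isospectral} if $\mathscr L(\Omega_\tau)$ does not depend on $\tau$, and \emph{trivial} if all the $\Omega_\tau$ are congruent.
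\end{definition}

A family whose boundaries are parametrized by a $\sC^6$ map $(\tau,s)\mapsto\gamma_\tau(s)$ is regular.

\medskip
\textbf{Question 2 (Deformational Rigidity).} \textit{Is every isospectral deformation of a Birkhoff table trivial?}

\subsection{Main Results}

The first result answers Question 2 near every ellipse, assuming one reflection symmetry.

\begin{thmA}
Let $\mathscr E$ be an ellipse, possibly a disk, and let $C_0>0$. There is $\varepsilon>0$ with the following property. If $\Omega\in\cB^6(C_0)$ has an axis of symmetry and lies within Hausdorff distance $\varepsilon$ of $\mathscr E$, then every regular isospectral deformation of $\Omega$ through axis-symmetric tables is trivial.

In particular this holds for all axis-symmetric tables in a $\sC^6$-neighborhood of $\mathscr E$.
\end{thmA}

The second result answers both questions for generic tables. It assumes neither symmetry nor closeness to an ellipse.

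\begin{thmB}
Let $r\ge100$ be an integer, or let $r=\infty$. There is a dense $G_\delta$ set $\mathcal R\subset\cB^r$ such that every $\Omega\in\mathcal R$ has the following properties.
\begin{enumerate}
\item If the marked length spectrum of $\widetilde\Omega\in\cB^r$ agrees with that of $\Omega$ at all sufficiently small rotation numbers, then $\widetilde\Omega$ is congruent to $\Omega$.
\item Every isospectral deformation of $\Omega$ through $\sC^r$ tables is trivial.
\end{enumerate}
\end{thmB}

\begin{remark}
\textbf{(i)} In Theorem A the axis may be close to either axis of $\mathscr E$, and it may depend on $\tau$.\\
\textbf{(ii)} In Theorem B the table $\widetilde\Omega$ need not be generic or close to $\Omega$.\\
\textbf{(iii)} The set $\mathcal R$ is not explicit, and we do not claim that it is open. So Theorem B does not contain Theorem A, and it does not settle Questions 1 and 2 for every table. We have not optimized the bound $r\ge100$.
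\end{remark}

\subsection{Comparison with Previous Literature}

The two results closest to Theorem A are the following.
\begin{itemize}
\item[(i)] De Simoi, Kaloshin and Wei \cite{DKW} proved rigidity among sufficiently smooth axis-symmetric tables close to a \emph{disk}. They reduce the problem to the injectivity of an operator built from symmetric orbits of type $(1,q)$.
\item[(ii)] Fierobe, Kaloshin and Sorrentino \cite{FKS} proved rigidity close to any ellipse, for tables and deformations with \emph{two} perpendicular axes of symmetry. They add conditions coming from KAM curves, and the smoothness they need depends on the eccentricity.
\end{itemize}
Theorem A contains both statements. On an ellipse, the averages over KAM curves vanish on every deformation that is odd under the central symmetry, so they cannot detect these deformations. We use instead one symmetric orbit of each type $(p,q)$. The operator of \cite{DKW} for ellipses was studied numerically in \cite{AD}. We do not decide whether that smaller family of conditions suffices.

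Kaloshin and Sorrentino \cite{KS} showed that a table close to an ellipse, with the marked length spectrum of an ellipse, is an ellipse. This relies on integrability and does not concern the isospectral sets of nearby tables. In that direction, Huang \cite{Huang} recently classified the infinitesimal deformations of an ellipse whose orbit sums are constant along every rational caustic with rotation number in an interval. Our Theorem \ref{thm:ellipse} has a similar conclusion, but we know the sum on only one orbit of each caustic. Three ingredients of its proof have counterparts in \cite{Huang}: automatic analyticity, rotation numbers accumulating at a rational, and differentiation in the caustic parameter to bound the order of a pole. Complex singularities of such sums were used earlier in \cite{DR,PR,KS}.

Concerning Theorem B, the following was known.
\begin{itemize}
\item[(iii)] For a generic table, the marked length spectrum determines the eigendata of the Aubry--Mather periodic orbits \cite{HKS}.
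\item[(iv)] Marked length isospectral sets of smooth tables are compact \cite{Vig}. The structure theorem behind this result is used below, only when $r=\infty$.
\item[(v)] The Taylor series of $\beta$ at $0$ does not always determine the table \cite{BK}.
\end{itemize}
For other kinds of billiards, see \cite{DKL} on analytic dispersing billiards with symmetries and \cite{Shi} on the stadium. We know of no earlier result giving determination, or rigidity under all deformations, for a dense set of Birkhoff tables.

\subsection{Organization of the Article}
\begin{itemize}
\item Section \ref{sec:outline} describes the two proofs.
\item Section \ref{sec:tools} contains the tools they share.
\item Section \ref{sec:operator} computes the kernel of the isospectral operator near an ellipse.
\item Section \ref{sec:high} studies perturbations of high frequency.
\item Section \ref{sec:proofs} proves the Main Theorems.
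\item Appendices \ref{app:ab}, \ref{app:carlson} and \ref{app:bounds} contain a Taylor expansion, a uniqueness lemma for holomorphic functions, and the a priori bounds needed when $r=\infty$.
\end{itemize}

\section{Outline of the proofs of the Main Theorems}\label{sec:outline}

For Theorem A, we study the derivative $n=\partial_\tau h_\tau$ of an isospectral deformation. It satisfies one linear equation for each type $(p,q)$.

\medskip\noindent\textbf{Step 1 (orbits near the boundary).}
The equations of type $(1,q)$ control the high Fourier modes of $n$. By compactness, it is then enough to treat the ellipse itself. There the same equations continue $n$ holomorphically to the complexified ellipse minus two slits.

\medskip\noindent\textbf{Step 2 (orbits near the separatrix).}
Letting $p/q\to1/2$ with $q-2p$ fixed gives a functional equation for $n$. It removes the slits, except for their four endpoints.

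\medskip\noindent\textbf{Step 3 (intermediate orbits).}
The remaining equations show that these four points are at most simple poles. Hence $n$ is an infinitesimal translation.

\medskip
For Theorem B, Baire's theorem reduces the problem to the following. Given a table $h_0$, find a nearby table all of whose isospectral partners are nearly congruent to $h_0$.

\medskip\noindent\textbf{Step 1 (marking the table).}
We add to $h_0$ a few small waves of frequency close to a large integer $N$. The lengths $M_h(p/q)$ with $q$ near $N$ force every partner to carry waves with the same frequencies and amplitudes.

\medskip\noindent\textbf{Step 2 (reading the mark).}
The dependence of these lengths on $p$ records how two functions $a$ and $b$, attached to the underlying table, modulate the waves. Enough waves determine $a$ and $b$ up to a shift and a reflection, and $4b+a'$ determines the curvature.

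\section{Isospectral deformations and orbits near the boundary}\label{sec:tools}

We write $\mean{v}$ for the mean of a function $v$ on $\TT$, and $\widehat v(j)=\mean{ve^{-ijx}}$. The Sobolev spaces on $\TT$ are denoted by $H^s$.

\subsection{The action}

We use the generating function of Bialy and Mironov \cite{BM}, which is linear in $h$. A \emph{configuration} of type $(p,q)$ is a real sequence $\psi=(\psi_k)_{k\in\ZZ}$ with $\psi_{k+q}=\psi_k+2\pi p$ and $0\le\psi_k-\psi_{k-1}\le2\pi$. Put
\[
\theta_k=\frac{\psi_k+\psi_{k-1}}2,\qquad\varphi_k=\frac{\psi_k-\psi_{k-1}}2,\qquad
A_h(\psi)=\sum_{k=0}^{q-1}2h(\theta_k)\sin\varphi_k .
\]
With $F(\psi,\varphi)=\int_0^\varphi\rho(\psi+\sigma)\sin\sigma\,d\sigma$, differentiation gives
\begin{equation}\label{eq:grad}
\partial_{\psi_k}A_h=F(\psi_k,\varphi_{k+1})-F(\psi_k,-\varphi_k)
=\big(\gamma(\theta_k)-\gamma(\theta_{k+1})\big)\cdot e^{i\psi_k},
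\end{equation}
where the dot is the Euclidean scalar product. So the critical points with all $\varphi_k\in(0,\pi)$ are exactly the orbits of type $(p,q)$. The $k$-th reflection occurs at $\gamma(\theta_k)$ with angle $\varphi_k$, and the next side has direction $ie^{i\psi_k}$. Summation by parts shows that the length of the orbit is $A_h(\psi)$.

A configuration is \emph{symmetric} if $\psi_{-1-k}=-\psi_k$ for all $k$. In that case $\theta_0=0$. For even $h$, a \emph{symmetric maximizer} is a maximum point of $A_h$ among the symmetric configurations of a given type.

\begin{proposition}\label{prop:max}
Maximizers of $A_h$ are billiard orbits, and so are symmetric maximizers when $h$ is even. In particular $M_h(p/q)=\max A_h$, which is continuous in $h\in\sC^0$.
\end{proposition}

\begin{proof}
This is the usual gradient argument for twist maps (see \cite{Gole}). Both functions $\varphi\mapsto F(\psi,\pm\varphi)$ increase strictly on $[0,\pi]$ from $0$ to $h(\psi)+h(\psi+\pi)$. By \eqref{eq:grad}, if $\varphi_k=0$ then $\partial_{\psi_k}A_h\ge0\ge\partial_{\psi_{k-1}}A_h$. If $\varphi_k=\pi$ the reverse inequalities hold. Hence $\psi+\sigma\nabla A_h$ is a configuration for small $\sigma>0$. It is symmetric if $\psi$ is symmetric and $h$ is even. So $\nabla A_h=0$ at both kinds of maximizers. Then $\varphi_k\in\{0,\pi\}$ would force $\varphi_{k+1}=\varphi_k$, and so on, contradicting $\sum_{k=0}^{q-1}\varphi_k=\pi p$.
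\end{proof}

\begin{proposition}\label{prop:iso}
Along an isospectral deformation, $M_{h_\tau}$ does not depend on $\tau$. If the deformation is also regular, and $h_\tau$ is even for $\tau$ in an open interval, then for these $\tau$ the function $n_\tau=\partial_\tau h_\tau$ satisfies $A_{n_\tau}(\psi)=0$ for every symmetric maximizer $\psi$ of $h_\tau$.
\end{proposition}

\begin{proof}
The length spectrum of a $\sC^3$ table has measure zero, by Sard's theorem (\cite[Section 4]{DKW}, \cite[Section 3.1]{FKS}). The maximum and the symmetric maximum of $A_{h_\tau}$ are continuous in $\tau$ and belong to $\mathscr L(\Omega_0)$, so they are constant. If $\psi$ is a symmetric maximizer for $h_{\tau_0}$, then $\tau\mapsto A_{h_\tau}(\psi)$ is therefore maximal at $\tau_0$. Its derivative there is $A_{n_{\tau_0}}(\psi)$.
\end{proof}

\subsection{Orbits of small rotation number}

The \emph{Lazutkin parametrization} $\theta=X(x)$ is defined by
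\begin{equation}\label{eq:laz}
X(0)=0,\qquad X(x+2\pi)=X(x)+2\pi,\qquad \rho(X)\,\mu^3=c,\quad\text{where }\mu=X'
\end{equation}
and $c>0$ is a constant. Note that $\mean\mu=1$. The next statement is a version of Lazutkin's normal form \cite{Laz}. We prove it because we need to count derivatives.

\begin{proposition}\label{prop:nf}
Let $6\le r<\infty$ and $h\in\cB^r(C_0)$. There is a function
\[
\Psi(t,\omega)=X(t)+\sum_{1\le j\le(r-4)/2}\omega^{2j}\Psi_j(t),
\]
with $X-t$ bounded in $\sC^{r-1}(\TT)$ and $\Psi_j$ bounded in $\sC^{r-1-2j}(\TT)$, which has the following property. Define $\Theta$ and $\Phi$ by $(\Theta\pm\Phi)(t,\omega)=\Psi(t\pm\omega/2,\omega)$. If $\omega=2\pi p/q$ and $q\omega^{r-2}$ is small enough, then for each orbit of type $(p,q)$ there is $t$ such that
\[
\theta_k=\Theta(t+k\omega,\omega)+\cO(q^2\omega^{r-1}),\qquad
\varphi_k=\Phi(t+k\omega,\omega)+\cO(q^2\omega^{r}).
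\]
If $h$ is even and the orbit is symmetric, one can take $t=0$. All bounds depend only on $r$ and $C_0$.
\end{proposition}

\begin{proof}
For $\Psi$ of the stated form and regularity, consider the error in the orbit equation,
\[
E=F(\Psi,\varphi_+)-F(\Psi,\varphi_-),\qquad
\varphi_\pm=\tfrac12\big(\Psi(t\pm\omega,\omega)-\Psi(t,\omega)\big).
\]
It is odd in $\omega$. The function $F/\varphi^2$ is $\sC^{r-2}$, and $\varphi_\pm=\pm\frac\omega2\int_0^1\partial_t\Psi(t\pm\sigma\omega,\omega)\,d\sigma$. So Taylor's formula gives
\[
E=\sum_{0\le j\le(r-4)/2}\omega^{2j+3}R_j(t)+\cO(\omega^r),\qquad R_j\in\sC^{r-3-2j}.
\]
The first coefficient is $R_0=(\rho(X)X'^3)'/(12X')$, which vanishes by \eqref{eq:laz}. Linearizing this expression shows that adding $\omega^{2j}\mu v_j$ to $\Psi$ adds $cv_j''/(4\mu)$ to $R_j$, and leaves $R_0,\dots,R_{j-1}$ unchanged.

The $t$-derivative of $2h(\Theta)\sin\Phi$ has mean zero. By \eqref{eq:grad} this says that $\mean{E\,\partial_t\Psi}=0$. Hence, if $R_0=\dots=R_{j-1}=0$, then $\mean{\mu R_j}=0$. We can then solve
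\begin{equation}\label{eq:v}
v_j''=-4\mu R_j/c,\qquad\mean{v_j}=0,
\end{equation}
and set $\Psi_j=\mu v_j\in\sC^{r-1-2j}$. Starting from $\Psi=X$, we arrive inductively at $E=\cO(\omega^r)$. If $h$ is even, then $X$ and all the $R_j$ and $v_j$ are odd, so $\Theta$ is odd in $t$.

The map $(t,y)\mapsto(\Theta,\Phi)(t,y)$ is bounded in $\sC^2$ and has differential $\operatorname{diag}(\mu,\mu/2)$ at $y=0$. It therefore gives coordinates on a uniform neighborhood of $\{\varphi=0\}$. Since $\partial_\varphi F$ is comparable to $\varphi$, the bound on $E$ shows that the billiard map takes the form
\[
(t,y)\mapsto(t+y,y)+\cO(y^{r-1}).
\]
On an orbit of type $(p,q)$ some $\varphi_k$ is at most $\omega/2$. As $q\omega^{r-2}$ is small, it follows that all $y_k$ are $\cO(\omega)$ and that they differ from one another by $\cO(q\omega^{r-1})$. Since $t_q-t_0=q\omega$, we get $y_k=\omega+\cO(q\omega^{r-1})$ and $t_k=t_0+k\omega+\cO(q^2\omega^{r-1})$. The estimates follow, because $\partial_t\Phi=\cO(y)$ and $q\omega\ge1$. In the symmetric case $\theta_0=0$ gives $t_0=0$.
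\end{proof}

Given $n\in H^2\subset\sC^{3/2}$, set $u=\mu\cdot(n\circ X)$. Taylor's formula gives
\begin{equation}\label{eq:ab}
\frac2\omega\,n(\Theta)\sin\Phi=u+\omega^2(au'+bu)+\cO(\omega^3\|n\|_{H^2}).
\end{equation}
The real functions $a,b\in\sC^2(\TT)$ do not depend on $n$. They depend continuously on $h\in\cB^6$ and are bounded on $\cB^6(C_0)$. In Appendix \ref{app:ab} we show that
\begin{equation}\label{eq:abformula}
a'=\frac{\mu''}{15\mu}+\frac{\mu^2}{120}+\mathrm{const},\qquad
4b+a'=-\frac{\mu^2}8+\mathrm{const}.
\end{equation}

\section{The isospectral operator near an ellipse}\label{sec:operator}

In this section $h$ is even. The \emph{isospectral operator} $T_h$ sends an even function $n\in H^2$ to the family of numbers $A_n(\psi)$, where $\psi$ runs over the symmetric maximizers of $h$ of all types. Its kernel contains the infinitesimal translation $\cos\theta$, because $2\cos\theta_k\sin\varphi_k=\sin\psi_k-\sin\psi_{k-1}$.

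\subsection{High Fourier modes}

The following estimate adapts an argument of \cite{DKW}, with M\"obius inversion as in \cite{FKS}. We denote the M\"obius function by $\mathscr M$.

\begin{proposition}\label{prop:high}
There are $q_0$ and $C$, depending only on $C_0$, with the following property. Let $h\in\cB^6(C_0)$ and $n\in H^2$ be even, and let $q_1\ge q_0$. Suppose that for each $q\ge q_1$, $A_n$ vanishes on a symmetric orbit of type $(1,q)$. Then $u=\mu\cdot(n\circ X)$ satisfies
\[
|\widehat u(q)|\le Cq^{-3}\|u\|_{H^2},\qquad q\ge q_1.
\]
\end{proposition}

\begin{proof}
The $H^2$ norms of $n$ and $u$ are comparable. Normalize $\|u\|_{H^2}=1$ and let $\omega=2\pi/q$. By Proposition \ref{prop:nf} and \eqref{eq:ab}, the average of $u+\omega^2(au'+bu)$ over the $q$ points $k\omega$ is $\cO(q^{-3})$. The function $au'+bu$ is bounded in $H^1$, so its average over these points differs from its mean by $\cO(1/q)$. Therefore
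\[
\mean u+\omega^2\mean{au'+bu}+2s(q)=\cO(q^{-3}),\qquad\text{where }s(q)=\sum_{j\ge1}\widehat u(jq).
\]
Since $\widehat u(l)=o(l^{-2})$, we have $s(q)=o(q^{-2})$. Letting $q\to\infty$ shows that the two means vanish, so $s(q)=\cO(q^{-3})$. Finally, $\widehat u(q)=\sum_{m\ge1}\mathscr M(m)s(mq)$.
\end{proof}

\subsection{The kernel for an ellipse}

\begin{theorem}\label{thm:ellipse}
Let $h$ be an even support function of an ellipse, and let $n\in H^2$ be even. Suppose that for each type, $A_n$ vanishes on a symmetric orbit of that type. Then $n$ is a multiple of $\cos\theta$.
\end{theorem}

For a disk the hypothesis gives $\widehat n(0)+2\sum_{j\ge1}\widehat n(jq)=0$ for all $q\ge2$. Letting $q\to\infty$ gives $\widehat n(0)=0$, and M\"obius inversion concludes the proof.

From now on the eccentricity $e$ lies in $(0,1)$. After subtracting a multiple of $\cos\theta$, we assume that $n(0)=0$. We rescale the ellipse and write it in its principal axes as $(\sin\phi,-\sqrt{1-e^2}\cos\phi)$. The point $\theta=0$ is a vertex. We may take it to be $\phi=0$ (the \emph{minor case}) or $\phi=\pi/2$ (the \emph{major case}).

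In the rest of this section $k$ is the modulus of the Jacobi functions, and $K,K'$ are the complete elliptic integrals. We use the classical description of the billiard in an ellipse (\cite{CF}; see also \cite[Section 2]{Huang}). Every orbit of rotation number less than $1/2$ is tangent to a confocal ellipse, of some eccentricity $k\in(e,1)$. With $\lambda^2=1-e^2/k^2$, it is given by
\[
\phi_j=\am(y+j\delta,k),\qquad\sin\varphi_j=\frac{\lambda}{\sqrt{1-e^2\sin^2\phi_j}}.
\]
Here $\delta\in(0,2K)$ is defined by $\sn(\delta/2)=\lambda/\sqrt{1-e^2}$, or equivalently by
\begin{equation}\label{eq:delta}
\sn(K-\delta/2)=e/k .
\end{equation}
The rotation number $\delta/4K$, as a function of $k$, is an increasing analytic diffeomorphism from $(e,1)$ onto $(0,1/2)$. We write $k(\cdot)$ for its inverse.

Regard $f=n/\sqrt{1-e^2\sin^2\phi}$ as a function of $\phi$, and put $g_k(y)=f(\am(y,k))$. Let $y_0=0$ in the minor case and $y_0=K$ in the major case. Then $g_k$ is even about $y_0$, and the hypothesis says that
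\begin{equation}\label{eq:sum}
\sum_{j=0}^{q-1}g_k(y_0+4Kj/q)=0\qquad\text{for }k=k(p/q),\quad p/q<1/2 .
\end{equation}

The first lemma is the known argument for deformations with two symmetries \cite{GM,HZ,FKS}.

\begin{lemma}\label{lem:odd}
We have $f(\phi+\pi)=-f(\phi)$ and $f(\pi-\phi)=\varsigma f(\phi)$, where $\varsigma=-1$ in the minor case and $\varsigma=1$ in the major case. Moreover $f(\pm\pi/2)=0$.
\end{lemma}

\begin{proof}
Divide \eqref{eq:sum} by $q$ and let $p/q$ converge, with $q\to\infty$. This gives
\[
\int_0^{2\pi}f(\phi)(1-k^2\sin^2\phi)^{-1/2}\,d\phi=0
\]
for $k\in(e,1)$, hence for $|k|<1$ by analyticity. Expanding in $k$, we see that $f$ is orthogonal to all $\sin^{2j}\phi$, and so to all $\cos2j\phi$. The $\pi$-periodic part of $f$ is even in both cases, so it vanishes. The other claims follow from the symmetry of $n$ and, in the major case, from $n(0)=0$.
\end{proof}

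We now regard $f$ as a function of $z=e^{i\phi}$, and put $s=\sin\phi=(z-1/z)/2i$. Lemma \ref{lem:odd} becomes
\begin{equation}\label{eq:sym}
f(-z)=-f(z),\qquad f(-1/z)=\varsigma f(z).
\end{equation}
Let $\Sigma$ be the subset of the Riemann sphere where $s$ is infinite, or real with $|s|\ge1/e$. It consists of two slits. Their four endpoints are the points where $s=\pm1/e$.

\begin{lemma}\label{lem:slit}
The function $f$ extends holomorphically to the complement of $\Sigma$.
\end{lemma}

\begin{proof}
On the ellipse, $\rho$ is proportional to $(1-e^2\sin^2\phi)^{3/2}$. Hence the Lazutkin coordinate $x$ is given by $\phi=\am(y_0+2Kx/\pi,e)$, and $u(x)$ is a constant multiple of $f(\phi)$. Fix $0<\sigma<\sigma'<\pi K'(e)/2K(e)$.

For $k=k(1/q)$, define $t=t_q(x)$ by $\phi=\am(y_0+2Kt/\pi,k)$. The map $t_q$ is odd, it commutes with the shift by $\pi$, and
\[
t_q'=\frac{K(e)}{K(k)}\Big(1-(k^2-e^2)\frac{\sn^2}{\dn^2}\Big)^{-1/2}.
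\]
Here $\sn/\dn$ has modulus $e$ and is evaluated at $y_0+2K(e)x/\pi$, so it is holomorphic and bounded for $|\im x|\le\sigma'$. Also $k^2-e^2=k^2\lambda^2=\cO(q^{-2})$. Thus $t_q-x$ and $t_q'-1$ are $\cO(q^{-2})$ on this strip.

Consider the space of real even functions $V$ with $V(x+\pi)=-V(x)$ and finite norm $\|V\|=\sup_l e^{\sigma|l|}|\widehat V(l)|$. For $V$ in place of $u$, equation \eqref{eq:sum} with $p=1$ holds automatically when $q$ is even. When $q$ is odd it reads
\[
L_q(V):=\sum_{m\ge1}\mean{Ve^{-imqt_q}t_q'}=0 .
\]
For $l\ge1$, the function $e^{-il(t_q-x)}t_q'-1$ is $\cO(lq^{-2}e^{Cl/q^2})$ for $|\im x|\le\sigma'$. Convolving its Fourier coefficients with those of $V$ gives
\[
|\mean{Ve^{-ilt_q}t_q'}-\widehat V(l)|\le Clq^{-2}e^{Cl/q^2}e^{-\sigma l}\|V\| .
\]
Summing over $l=mq$, we obtain $|L_q(V)-\widehat V(q)|\le Cq^{-1}e^{-\sigma q}\|V\|$ for large $q$. By the contraction principle, if $q_1$ is large there is $V$ in this space with $\widehat V(l)=\widehat u(l)$ for $|l|<q_1$ and $L_q(V)=0$ for all odd $q\ge q_1$.

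Proposition \ref{prop:high} applies to $u-V$. It gives $\|u-V\|_{H^2}\le Cq_1^{-1/2}\|u-V\|_{H^2}$, so $u=V$ if $q_1$ is large. Since $\sigma$ was arbitrary, $y\mapsto f(\am(y,e))$ is holomorphic for $|\im y|<K'(e)$.

For modulus $e$, the function $\sn$ maps the rectangle $|\re y|<K$, $|\im y|<K'$ conformally onto the plane slit along $\pm[1,\infty)$. It maps the vertical sides onto $\pm[1,1/e)$. Hence $z=\cn y+i\sn y$ maps $\{|\im y|<K'\}/4K\ZZ$ conformally onto the complement of $\Sigma$.
\end{proof}

\begin{lemma}\label{lem:four}
The function $f$ extends holomorphically to the sphere minus the four endpoints of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\ell=2\operatorname{artanh}e$ and $g(y)=f(\am(y,1))$. For modulus $1$ we have $s=\tanh y$ and
\[
z=\frac{1+i\tanh(y/2)}{1-i\tanh(y/2)} .
\]
This is a conformal map from $\CC/2\pi i\ZZ$ onto the sphere minus $\{\pm i\}$. By Lemma \ref{lem:slit}, $g$ is holomorphic outside the segments
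\begin{equation}\label{eq:segments}
[-\ell/2,\ell/2]+i\pi/2+i\pi\ZZ .
\end{equation}
By \eqref{eq:sym}, $g(y+i\pi)=\varsigma g(y)$ and $g(-y)=-\varsigma g(y)$. Since $f$ vanishes at $z=\pm i$, the function $g$ decays exponentially as $\re y\to\pm\infty$.

Fix an odd integer $m\ge1$. Let $q\to\infty$ through the primes, and take $p=(q-m)/2$ and $k=k(p/q)$. Then $k\to1$. By \eqref{eq:delta},
\[
\Delta:=2K/q=(2K-\delta)/m\longrightarrow\ell/m .
\]
The sequence $(-1)^jg_k(y_0+j\Delta)$ has period $q$, and \eqref{eq:sum} is its sum over $j=0,2,\dots,2q-2$. As $q$ is odd, its sum over any $q$ consecutive indices vanishes. We choose the indices with $y_0+j\Delta\in(-K,K]$. On this interval $|g_k(y)|\le C\cn y\le C\sech y$, because $f$ is Lipschitz and vanishes at $\phi=\pm\pi/2$. Dominated convergence gives
\[
\sum_{j\in\ZZ}(-1)^jg\big((j+\iota)\ell/m\big)=0,
\]
where $\iota=0$ in the minor case and $\iota=1/2$ in the major case.

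Let $\mathcal Fg(\xi)=\int_\RR g(y)e^{-i\xi y}dy$. By Poisson summation and the parity of $g$,
\[
\sum_{l\ge1\text{ odd}}\chi(l)\,\mathcal Fg(\pi lm/\ell)=0,
\]
where $\chi(l)=1$ in the minor case and $\chi(l)=(-1)^{(l-1)/2}$ in the major case. This holds for all odd $m\ge1$. The function $\chi$ is completely multiplicative on odd integers, and $\mathcal Fg$ decays exponentially. So M\"obius inversion gives $\mathcal Fg(\pi m/\ell)=0$ for every odd $m$. By Poisson summation again,
\begin{equation}\label{eq:functional}
g(y)=-\sum_{j\ne0}(-1)^jg(y+j\ell),\qquad y\in\RR .
\end{equation}
This identity extends to $|\im y|<\pi/2$. Since $g(y+i\pi)=\varsigma g(y)$, it then holds whenever $\im y\notin\pi/2+\pi\ZZ$. The segments \eqref{eq:segments} have length exactly $\ell$, so the right side of \eqref{eq:functional} is holomorphic in the whole strip $|\re y|<\ell/2$. It extends $g$ across the open segments.
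\end{proof}

\begin{lemma}\label{lem:poles}
The four singularities of $f$ are at most simple poles.
\end{lemma}

\begin{proof}
For $k\in(e,1)$, the function $g_k(y)=f(\cn y+i\sn y)$ is now holomorphic except where $\sn^2y=e^{-2}$. It satisfies
\begin{gather*}
g_k(y+2K)=-g_k(y),\qquad g_k(y+2iK')=\varsigma g_k(y),\\
g_k(2K+2iK'-y)=g_k(y).
\end{gather*}
By \eqref{eq:delta} and the identity $\sn(y+iK')=1/(k\sn y)$, its only possible singularities in the rectangle $[0,2K]+i[0,2K']$ are $P_\pm=K+iK'\pm\delta/2$. Both lie over the same point $z_*$, where $s=1/e$. By continuity, $z_*$ does not depend on $k$. The symmetries \eqref{eq:sym} permute the four endpoints transitively, so it suffices to study $z_*$.

Near $z_*$, both $s$ and $w_k=\pi(y-P_+)/2K$ are local coordinates, and
\begin{equation}\label{eq:w}
\frac{dw_k}{ds}=\frac{\pi}{2K}\big((1-s^2)(1-k^2s^2)\big)^{-1/2}
\end{equation}
for a suitable branch of the root. Define
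\[
R(k,\xi)=\oint f\,\sin(\xi w_k)\,dw_k ,
\]
the integral being taken over a small circle about $z_*$. Fix a small complex disk $D$ centered at $1/4$. By \eqref{eq:w}, $R(k(\varrho),\xi)$ extends holomorphically to $(\varrho,\xi)\in D\times\CC$. Shrinking the circle shows that, uniformly on $D$,
\begin{equation}\label{eq:type}
|R(k(\varrho),\xi)|\le C_\alpha e^{\alpha|\xi|}\qquad\text{for every }\alpha>0 .
\end{equation}

\emph{The function $R$ is small at resonances.} Let $p/q\in D$ with $q$ odd, let $k=k(p/q)$, and put $\sigma=\pi K'/2K$. Equation \eqref{eq:sum} says that $\sum_{m\ge1\text{ odd}}c_{mq}=0$, where
\[
c_l=\frac\pi{2K}\int_0^{2K}g_k(y)\,e^{i\pi l(y-y_0)/2K}\,dy .
\]
Let $l$ be an odd multiple of $q$. The integrand is then $2K$-periodic. The exponential takes the same value at $P_+$ and $P_-$, because $\delta=4Kp/q$. Moreover $g_k(P_-+v)=g_k(P_+-v)$. The residue theorem on the rectangle therefore gives
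\[
(1-\varsigma e^{-2l\sigma})\,|c_l|=2e^{-l\sigma}|R(k,l)| .
\]
Together with \eqref{eq:type} and $|c_q|\le\sum_{m\ge3\text{ odd}}|c_{mq}|$, this yields
\begin{equation}\label{eq:small}
|R(k(p/q),q)|\le Ce^{-q/C}.
\end{equation}

\emph{The function $R$ vanishes.} Let $p_*/q_*\in D$ be a reduced fraction with $q_*$ even. Choose integers $p',q'$ with $p'q_*-q'p_*=1$. For each $j$, the integers $p=p'+jp_*$ and $q=q'+jq_*$ are coprime, $q$ is odd, and $p/q=p_*/q_*+1/(q_*q)$. Consider
\[
Z(\xi)=R\Big(k\Big(\frac{p_*}{q_*}+\frac1{q_*\xi}\Big),\xi\Big),\qquad
|\xi|>\frac1{q_*\dist(p_*/q_*,\partial D)} .
\]
By \eqref{eq:type} and \eqref{eq:small}, Lemma \ref{lem:carlson} applies to $\xi\mapsto Z(q'+q_*\xi)$. Hence $Z\equiv0$. Now fix $\xi\ne0$ and let $p_*/q_*$ tend to any real $\varrho\in D$, with $q_*\to\infty$. We get $R(k(\varrho),\xi)=0$. So $R(k,\cdot)\equiv0$ for all $k$ in an interval.

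\emph{The order of the pole.} Write $w=w_k$, and let $\dot w$ be its $k$-derivative at fixed $s$. Expand $R$ in powers of $\xi$, integrate by parts, and then differentiate in $k$. This gives
\begin{equation}\label{eq:moments}
\oint w^{2j}\,df=0,\qquad\oint w^{2j-1}\dot w\,df=0,\qquad j\ge1 .
\end{equation}
By \eqref{eq:w}, $d\dot w/dw=\mathrm{const}+ks^2/(1-k^2s^2)$, which has nonzero $s$-derivative at $s=1/e$. So $\dot w=\alpha_1w+\alpha_2w^2+\cdots$ with $\alpha_2\ne0$.

It follows that every holomorphic germ $G=\cO(w^2)$ can be written as
\[
G=w^2G_1(w^2)+w\dot w\,G_2(w^2)
\]
with $G_1,G_2$ holomorphic. Indeed, one chooses $G_2$ to match the odd parts, and what remains is even and $\cO(w^2)$. By \eqref{eq:moments}, $\oint G\,df=0$ for all such $G$. Thus $df$ has at most a double pole at $z_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ellipse}]
By Lemmas \ref{lem:four} and \ref{lem:poles}, $(1-e^2s^2)f$ is a linear combination of $z^{-2},\dots,z^2$. It is odd in $z$, so it is a combination of $\cos\phi$ and $\sin\phi$. The unit normal of the ellipse is
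\[
\frac{(\sqrt{1-e^2}\sin\phi,\,-\cos\phi)}{\sqrt{1-e^2\sin^2\phi}} .
\]
Hence $n$ is a linear function of the normal, that is, a combination of $\cos\theta$ and $\sin\theta$. Since $n$ is even, it is a multiple of $\cos\theta$.
\end{proof}

\subsection{The kernel for nearby tables}

\begin{corollary}\label{cor:near}
Let $h_j\in\cB^6(C_0)$ be even and converge uniformly to the support function $h$ of an ellipse. Then $\ker T_{h_j}=\RR\cos\theta$ for all large $j$.
\end{corollary}

\begin{proof}
Otherwise, along a subsequence, there are $n_j\in\ker T_{h_j}$ orthogonal to $\cos\theta$ such that $u_j=\mu_j\cdot(n_j\circ X_j)$ has norm $1$ in $H^2$. By Proposition \ref{prop:high}, the $u_j$ are bounded in $H^{9/4}$. So a subsequence converges in $H^2$ to a nonzero limit. By interpolation $h_j\to h$ in $\sC^5$. Hence $n_j$ converges uniformly to a nonzero even function $n\in H^2$, orthogonal to $\cos\theta$.

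For each type, symmetric maximizers of $h_j$ accumulate at a symmetric maximizer $\psi$ of $h$, and $A_n(\psi)=0$. By Proposition \ref{prop:max}, $\psi$ is an orbit. This contradicts Theorem \ref{thm:ellipse}.
\end{proof}

\section{Perturbations of high frequency}\label{sec:high}

No symmetry is assumed in this section. Fix an integer $r\ge99$ and a constant $C_0$. For a large integer $N$, put
\[
\Lambda=N^{1-1/r},\qquad\omega_*=N^{-1+1/(2r)},\qquad\eta=N^{3-3r/2},\qquad\epsilon=N^{-r-2}.
\]
Our perturbations will have size $\epsilon$. We first compute the marked length spectrum with the much smaller error $\eta$. This precision is available for $\sC^r$ tables because the action is stationary at an orbit.

\subsection{The resonant part of the marked length spectrum}

Let $\Pi$ be the Fourier multiplier $\chi(l/\Lambda)$, where $\chi$ is smooth, even, supported in $[-1,1]$ and equal to $1$ near $0$. It satisfies the standard bounds
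\[
\|\Pi v\|_{\sC^j}\le C\Lambda^{j-l}\|v\|_{\sC^l},\qquad
\|v-\Pi v\|_{\sC^l}\le C\Lambda^{l-j}\|v\|_{\sC^j}\qquad(l\le j).
\]
Let $h\in\cB^r(C_0)$ and let $\Psi$ be given by Proposition \ref{prop:nf}. Set $h^\sharp=h-\Pi h$ and $\Psi^\flat=t+\Pi(\Psi-t)$. Define $X^\flat,\Theta^\flat,\Phi^\flat,a^\flat,b^\flat$ from $\Psi^\flat$ in the same way as $X,\Theta,\Phi,a,b$ are obtained from $\Psi$. For $|\omega|\le1/\Lambda$ and $0\le j\le r$ we have
\begin{equation}\label{eq:smooth}
\|h^\sharp\|_{\sC^j}=\cO(N^{j+1-r}),\qquad\Psi-\Psi^\flat=\cO(N^{2-r}).
\end{equation}
In the same range, $\Psi^\flat-t$ is bounded in $\sC^{r-1}$ as a function of $(t,\omega)$. The functions $a^\flat,b^\flat$ are bounded in $\sC^{r-4}$, and they differ from $a,b$ by $o(1)$ in $\sC^1$, uniformly in $h$. Finally, put
\[
g(t,\omega)=\frac2\omega\,h^\sharp(\Theta^\flat)\sin\Phi^\flat=\sum_lc_l(\omega)e^{ilt},\qquad u=g(\cdot,0).
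\]

\begin{proposition}\label{prop:res}
For large $N$ and $0\le\omega\le\omega_*$, the following estimates hold with constants depending only on $r$ and $C_0$.
\begin{enumerate}
\item $c_l=\cO(N^{1-r})$, $\ \|u\|_{\sC^1}=\cO(N^{2-r})$, and $\sum_{|l|\ge N^2}|c_l|=\cO(\eta)$.
\item Each $c_l$ is within $\cO(\eta)$ of its Taylor polynomial $\tau_l$ of degree $r-3$ at $0$. This polynomial is even in $\omega$ and has the form
\[
\tau_l(\omega)=\widehat u(l)+(a^\flat u'+b^\flat u)^\wedge(l)\,\omega^2+\cO(N^{3-r})\,\omega^4+\cdots .
\]
\item There is a polynomial $P$ of degree at most $3r^2$, depending on $h$ and $N$, such that whenever $N/2\le q\le N^2$ and $\omega=2\pi p/q\le\omega_*$,
\[
\frac{M_h(p/q)}{2\pi p}=P(\omega)+\max_t\sum_{j\ne0}c_{jq}(\omega)e^{ijqt}+\cO(\eta).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:smooth}, $\partial_t^jg=\cO(N^{j+1-r})$ for $j\le r-2$. This gives (1).

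The functions $\Theta^\flat$ and $g$ are even in $\omega$. In particular $N\partial_\omega\Theta^\flat=\cO(N\omega_*)=\cO(N^{1/2})$. In the chain rule, each further derivative falling on $h^\sharp$ costs a factor $N$. It comes either with a factor $\partial_\omega\Theta^\flat$, or with a derivative of $\Theta^\flat$ of order at least two. Hence $\partial_\omega^jg=\cO(N^{1-r+j/2})$ for $j\le r-2$. Since $N^{1-r}(N^{1/2}\omega_*)^{r-2}\le\eta$, this proves (2). The coefficient of $\omega^2$ is computed as in \eqref{eq:ab}.

For (3), consider the configurations $\psi^t_k=\Psi^\flat(t+(k+\frac12)\omega,\omega)$. By Proposition \ref{prop:nf} and \eqref{eq:smooth}, a maximizer of $A_h$ differs from some $\psi^t$ by $\cO(N^{6-r})$ in each entry. A maximizer is a critical point, so
\[
0\le M_h(p/q)-\max_tA_h(\psi^t)\le CqN^{12-2r}=\cO(\eta).
\]
Let $G=\frac2\omega(\Pi h)(\Theta^\flat)\sin\Phi^\flat$. Since $p$ and $q$ are coprime,
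\[
\frac{A_h(\psi^t)}{2\pi p}=\frac1q\sum_{k=0}^{q-1}(G+g)(t+k\omega,\omega)
=\sum_{j\in\ZZ}\big(\widehat G(jq,\omega)+c_{jq}(\omega)\big)e^{ijqt}.
\]
A trigonometric polynomial of degree at most $\Lambda$ which is $\cO(1)$ on $\RR$ is also $\cO(1)$ on strips of width $\cO(1/\Lambda)$. So for complex $t,\omega$ with $|\im t|,|\omega|\le1/\Lambda$ we have $\im\Theta^\flat=\cO(1/\Lambda)$ and $\Phi^\flat=\cO(|\omega|)$, and $G$ is holomorphic and bounded there. The terms $\widehat G(jq,\omega)$ with $j\ne0$ therefore sum to $\cO(e^{-q/\Lambda})=\cO(\eta)$. The term $\widehat G(0,\omega)$ differs from its Taylor polynomial of degree $3r^2$ by $\cO((\Lambda\omega_*)^{3r^2})=\cO(\eta)$. We let $P$ be the sum of this polynomial and $\tau_0$.
\end{proof}

To extract information from (3), we fix $q$ and vary $p$.

\begin{lemma}\label{lem:sample}
Fix $m$. Let $N$ be large and $N/2\le q\le N^2$. Let $Q$ be a polynomial of degree at most $m$, with $|Q|\le1$ at all points $2\pi p/q\in(0,\omega_*]$ such that $p$ is coprime to $q$. Then $|Q|\le2$ on $[0,\omega_*]$, and the coefficient of $\omega^j$ in $Q$ is $\cO(N^j)$.
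\end{lemma}

\begin{proof}
Let $q$ have $s$ distinct prime divisors. By inclusion--exclusion, an interval of length $L$ contains at least $2^{-s}L-2^s$ integers coprime to $q$. By the divisor bound, $2^s=N^{o(1)}$. So every point of $[0,\omega_*]$ is within $N^{-1+o(1)}=o(\omega_*)$ of one of the given points. Both claims now follow from Markov's inequality $\sup|Q'|\le2m^2\omega_*^{-1}\sup|Q|$ on $[0,\omega_*]$.
\end{proof}

\subsection{Marking a table}

To each table we attach the real functions
\[
d=a',\qquad f=b-a'/2 .
\]
A tilde indicates the objects attached to a second table $\tilde h$.

\begin{definition}\label{def:match}
Let $w$ be a complex trigonometric polynomial. We say that $\tilde h$ \emph{matches $h$ on $w$} if there is a trigonometric polynomial $\tilde w$, with $|\widehat{\tilde w}(j)|=|\widehat w(j)|$ for all $j$, such that
\begin{gather}
|\widehat{aw}(j)|=|\widehat{\tilde a\tilde w}(j)|\quad\text{whenever }\widehat w(j)=0,\label{eq:m1}\\
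\mean{d|w|^2}=\mean{\tilde d|\tilde w|^2},\qquad\mean{f|w|^2}=\mean{\tilde f|\tilde w|^2}.\label{eq:m2}
\end{gather}
\end{definition}

The polynomial $\tilde w$ ranges over a compact set. So this condition on $\tilde h$ is closed in $\cB^6$.

Let $h_0\in\cB^\infty$, with Lazutkin parametrization $X_0$ and $\mu_0=X_0'$. Let $w_1,\dots,w_I$ be trigonometric polynomials. Put $N_\nu=N+\nu\lfloor N/(10I)\rfloor$, and define smooth functions $W_N$ and $h_N$ by
\begin{equation}\label{eq:mark}
\mu_0(x)\,W_N(X_0(x))=2\re\sum_{\nu=1}^Iw_\nu(x)e^{iN_\nu x},\qquad h_N=h_0+\epsilon W_N .
\end{equation}
Then $h_N\to h_0$ in $\sC^{r+1}$.

\begin{proposition}\label{prop:mark}
Let $\delta>0$. Suppose that for all large $N$ there is $\tilde h_N\in\cB^r(C_0)$ with $M_{\tilde h_N}=M_{h_N}$ at all rotation numbers up to $\delta$. Then every $\sC^{r-1}$ limit point $\tilde h$ of the sequence $(\tilde h_N)$ matches $h_0$ on each of $w_1,\dots,w_I$.
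\end{proposition}

\begin{proof}
After enlarging $C_0$, we apply Proposition \ref{prop:res} to both $h_N$ and $\tilde h_N$.

\emph{Step 1: the table $h_N$.} Since $h_0$ is smooth and $\Lambda=o(N)$, integration by parts shows that $h_0-\Pi h_0$ and $\Pi W_N$ are $\cO(N^{-\infty})$. So $h_N^\sharp=\epsilon W_N+\cO(N^{-\infty})$. Up to this error, $g/\epsilon$ is a finite sum of waves with phases $\pm N_\nu X_0^{-1}(\Theta^\flat)$ and amplitudes bounded in $\sC^{r-2}$. The function $X_0^{-1}(\Theta^\flat)-t$ is bounded in $\sC^{r-1}$, its $t$-derivative tends to $0$, and $N_\nu\le1.1N$. Integrating by parts $r-2$ times, and using Proposition \ref{prop:res}(1) for $|l|\ge N^2$, we get
\begin{equation}\label{eq:tail}
\sum_{|l|\ge1.4N}|c_l(\omega)|=\cO(\eta),\qquad0\le\omega\le\omega_* .
\end{equation}
Moreover $\|X^\flat-X_0\|_{\sC^1}=\cO(N^{3-r})$, and hence
\begin{equation}\label{eq:u}
u=2\epsilon\re\sum_\nu w_\nu e^{iN_\nu x}+\cO(\epsilon N^{4-r}).
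\end{equation}

\emph{Step 2: higher frequencies of the partner.} We compare the formulas of Proposition \ref{prop:res}(3) for the two tables. For $q=N^2$ both sums are $\cO(\eta)$. By Lemma \ref{lem:sample}, $P-\tilde P=\cO(\eta)$ on $[0,\omega_*]$. Therefore, for all $p,q$ as in Proposition \ref{prop:res}(3),
\begin{equation}\label{eq:maxes}
\max_t\sum_{j\ne0}\tilde c_{jq}(\omega)e^{ijqt}=\max_t\sum_{j\ne0}c_{jq}(\omega)e^{ijqt}+\cO(\eta).
\end{equation}
If $q\ge1.4N$, the right side is $\cO(\eta)$ by \eqref{eq:tail}. A real function $v$ of mean zero satisfies $\mean{|v|}\le2\max v$. So $\tilde c_q(2\pi p/q)=\cO(\eta)$. Lemma \ref{lem:sample}, applied to $\tilde\tau_q$, extends this bound to all $\omega\in[0,\omega_*]$. Summing over $q$ gives
\begin{equation}\label{eq:tail2}
\sum_{|l|\ge1.4N}|\tilde c_l(\omega)|=\cO(N^2\eta),\qquad0\le\omega\le\omega_* .
\end{equation}

\emph{Step 3: frequencies near $N$.} Let $0.7N\le q\le2N$. By \eqref{eq:tail} and \eqref{eq:tail2}, the terms with $|j|\ge2$ in \eqref{eq:maxes} contribute $\cO(N^2\eta)$. Hence $|c_q|-|\tilde c_q|=\cO(N^2\eta)$ at the points $2\pi p/q\le\omega_*$. At these points the real polynomial
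\[
D_q(\omega)=|\tau_q(\omega)|^2-|\tilde\tau_q(\omega)|^2
\]
is therefore $\cO(N^{3-r}\eta)$. By Lemma \ref{lem:sample}, its coefficients of $1$, $\omega^2$ and $\omega^4$ are
\begin{equation}\label{eq:coef}
\cO(N^{7-r}\eta)=\cO(\epsilon^2N^{14-r/2})=\cO(\epsilon^2N^{-30}).
\end{equation}

The constant coefficient gives $|\widehat{\tilde u}(q)|=|\widehat u(q)|+\cO(\epsilon N^{-15})$. Fix $\nu$ and write $w=w_\nu$. Let $\tilde w$ be the trigonometric polynomial whose $j$-th coefficient has the modulus of $\widehat w(j)$ and the argument of $\widehat{\tilde u}(N_\nu+j)$. It depends on $N$. By \eqref{eq:u},
\begin{equation}\label{eq:ut}
\widehat{\tilde u}(N_\nu+j)=\epsilon\,\widehat{\tilde w}(j)+\cO(\epsilon N^{-15}),\qquad|j|\le N/(20I),
\end{equation}
and the same holds without tildes.

Put $\mathcal Dw=iN_\nu a^\flat w+a^\flat w'+b^\flat w$, and define $\tilde{\mathcal D}\tilde w$ likewise. For each fixed $j$,
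\[
(\tilde a^\flat\tilde u'+\tilde b^\flat\tilde u)^\wedge(N_\nu+j)=\epsilon\,(\tilde{\mathcal D}\tilde w)^\wedge(j)+\cO(\epsilon N^{-14}),
\]
and again the same holds without tildes. Indeed, the frequencies of $\tilde u$ not covered by \eqref{eq:ut} contribute only $\cO(N^{2-r}N^{5-r})$, by the bounds on $\tilde u$ in $\sC^1$ and on $\tilde a^\flat,\tilde b^\flat$ in $\sC^{r-4}$.

We insert these expressions in \eqref{eq:coef}, with $q=N_\nu+j$. The coefficient of $\omega^2$ gives
\begin{equation}\label{eq:second}
\re\Big(\overline{\widehat w(j)}\,(\mathcal Dw)^\wedge(j)\Big)
=\re\Big(\overline{\widehat{\tilde w}(j)}\,(\tilde{\mathcal D}\tilde w)^\wedge(j)\Big)+o(1).
\end{equation}
If $\widehat w(j)=0$, the product of the constant and quartic coefficients of $\tau_q$, or of $\tilde\tau_q$, is $\cO(\epsilon N^{-15}N^{3-r})=o(\epsilon^2)$. In this case the coefficient of $\omega^4$ gives
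\begin{equation}\label{eq:fourth}
|(\mathcal Dw)^\wedge(j)|^2=|(\tilde{\mathcal D}\tilde w)^\wedge(j)|^2+o(1).
\end{equation}

\emph{Step 4: the limit.} Pass to a subsequence along which $\tilde h_N\to\tilde h$ and $\tilde w$ converges. Then $a^\flat,b^\flat$ converge in $\sC^1$ to the functions $a,b$ of $h_0$, and $\tilde a^\flat,\tilde b^\flat$ converge to those of $\tilde h$. Dividing \eqref{eq:fourth} by $N_\nu^2$ gives \eqref{eq:m1}. Since $a^\flat$ is real, Parseval's identity gives
\begin{align*}
\sum_j\re\Big(\overline{\widehat w(j)}\,(\mathcal Dw)^\wedge(j)\Big)&=\big\langle\big(b^\flat-\tfrac12(a^\flat)'\big)|w|^2\big\rangle,\\
\sum_j\frac j{N_\nu}\re\Big(\overline{\widehat w(j)}\,(\mathcal Dw)^\wedge(j)\Big)&=\tfrac12\mean{(a^\flat)'|w|^2}+\cO(1/N),
\end{align*}
and likewise with tildes. These sums are finite, so \eqref{eq:second} gives \eqref{eq:m2}.
\end{proof}

\subsection{Recovering the table}

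Let $\mathcal W$ be the countable set consisting of the constant $1$ and the polynomials $1+\zeta e^{ikx}$, where $k\ge1$ and $\zeta$ is a root of unity. Write $d_j$ and $f_j$ for the Fourier coefficients of $d$ and $f$. We call a table \emph{nondegenerate} if, for every $k\ge1$, the complex numbers $d_{k+2}\overline{d_2}$ and $d_{k+3}\overline{d_3}$ are linearly independent over $\RR$.

\begin{lemma}\label{lem:dense}
Nondegenerate tables are dense in $\cB^\infty$.
\end{lemma}

\begin{proof}
Fix $k$. The function $h\mapsto\im(d_{k+2}\overline{d_2}\,\overline{d_{k+3}}\,d_3)$ is continuous on the convex set $\cB^\infty$. It is real analytic along segments, as one sees by using \eqref{eq:abformula} to write $d_j$ as an integral in $\theta$. For $h=1+\sigma n$ and $j\ge2$, equations \eqref{eq:laz} and \eqref{eq:abformula} give
\[
d_j=\frac\sigma{45}\Big(\frac14-j^2\Big)(j^2-1)\,\widehat n(j)+\cO(\sigma^2).
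\]
Taking $\widehat n(j)=1$ for $2\le j\le k+2$ and $\widehat n(k+3)=i$, we see that the function is not identically zero. So it is nonzero on an open dense set. Baire's theorem concludes the proof.
\end{proof}

\begin{proposition}\label{prop:recover}
Let $h,\tilde h\in\cB^6$ have the same perimeter. If $h$ is nondegenerate and $\tilde h$ matches $h$ on every $w\in\mathcal W$, then the two tables are congruent.
\end{proposition}

\begin{proof}
The choice $w=1$ gives $|\tilde d_j|=|d_j|$ for all $j$, and $\tilde f_0=f_0$. Also $d_0=\tilde d_0=0$.

Fix $k\ge1$ and take $w=1+\zeta e^{ikx}$. After multiplying $\tilde w$ by a constant of modulus one, we have $\tilde w=1+\tilde\zeta e^{ikx}$ with $|\tilde\zeta|=1$. Note that
\[
i\,\widehat{aw}(j+k)=\frac{d_{j+k}}{j+k}+\zeta\,\frac{d_j}j,\qquad j\ge2 .
\]
So \eqref{eq:m1} and \eqref{eq:m2} give
\begin{equation}\label{eq:z}
\re(\zeta\overline z)=\re(\tilde\zeta\,\overline{\tilde z})
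\quad\text{for each $z$ in the list }\ d_k,\ f_k,\ d_{j+k}\overline{d_j}\ \ (j\ge2).
\end{equation}
The two sides define real linear maps $L,\tilde L$ from $\CC$ to the space of real sequences, with $L\zeta=\tilde L\tilde\zeta$. By nondegeneracy $L$ is injective. Its range is contained in that of $\tilde L$, so $\tilde L$ is injective with the same range. The map $O_k=\tilde L^{-1}L$ sends every root of unity to the unit circle. Hence it is a linear isometry of the plane. By \eqref{eq:z}, $\tilde z=O_kz$ for every $z$ in the list.

Replacing $\tilde d(x),\tilde f(x)$ by $\tilde d(\pm x+x_0),\tilde f(\pm x+x_0)$ composes each $O_k$ with a linear isometry. We choose the sign and $x_0$ so that $O_1$ becomes the identity. Then $\tilde d_{j+1}\overline{\tilde d_j}=d_{j+1}\overline{d_j}$ and $|\tilde d_j|=|d_j|\ne0$ for $j\ge2$. So $\tilde d_j/d_j$ is a constant of modulus one for $j\ge2$. Each $O_k$ therefore fixes the numbers $d_{j+k}\overline{d_j}$. These span $\CC$, so $O_k$ is the identity. Thus $\tilde d_k=d_k$ and $\tilde f_k=f_k$ for all $k$.

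By \eqref{eq:abformula}, $4f+3d=-\mu^2/8+\mathrm{const}$. Hence $\tilde\mu(\pm x+x_0)^2-\mu(x)^2$ is constant. The constant is zero, because $\mu$ and $\tilde\mu$ are positive with mean $1$. Integrating gives $\tilde X(\pm x+x_0)=\pm X(x)+\theta_0$. By \eqref{eq:laz}, $\tilde\rho(\pm\theta+\theta_0)$ is then a constant multiple of $\rho(\theta)$. So the tables are similar. They have equal perimeters, and hence they are congruent.
\end{proof}

Let $\dist(h,\tilde h)$ be the infimum of the Hausdorff distances between $h$ and the isometric copies of $\tilde h$.

\begin{corollary}\label{cor:mark}
Let $h_0\in\cB^\infty$ be nondegenerate, and let $r\ge99$ and $C_0,\delta>0$. Every $\sC^{r+1}$-neighborhood of $h_0$ contains a table $h\in\cB^\infty$ with the following property. If $\tilde h\in\cB^r(C_0)$ and $M_{\tilde h}=M_h$ at all rotation numbers up to $\delta$, then $\dist(\tilde h,h_0)<\delta$.
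\end{corollary}

\begin{proof}
Suppose not, and enumerate $\mathcal W$ as $w_1,w_2,\dots$. Fix $I$. For all large $N$, the table $h_N$ of \eqref{eq:mark} has a partner $\tilde h_N$ as in Proposition \ref{prop:mark}, with $\dist(\tilde h_N,h_0)\ge\delta$. The closure of $\cB^r(C_0)$ in $\sC^{r-1}$ is compact, so these partners have a limit point $\tilde h^{I}$ in it. This table matches $h_0$ on $w_1,\dots,w_I$, has the perimeter of $h_0$, and satisfies $\dist(\tilde h^I,h_0)\ge\delta$. A limit point of $\tilde h^I$ as $I\to\infty$ contradicts Proposition \ref{prop:recover}.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\subsection{Proof of Main Theorem A}

We center every table by removing the first harmonics of its support function. This is a translation, and afterwards every axis of symmetry passes through the origin. Call an axis-symmetric table \emph{good} if $\ker T_h=\RR\cos\theta$ whenever it is rotated so that its support function $h$ is even.

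For small $\varepsilon$, every axis-symmetric table in $\cB^6(2C_0)$ within distance $2\varepsilon$ of $\mathscr E$ is good. Otherwise, after centering and rotating, a subsequence of counterexamples would contradict Corollary \ref{cor:near}.

Let $(\Omega_\tau)$ be a deformation as in the theorem. The set of $\tau$ for which $\Omega_\tau$ is congruent to $\Omega$ is closed. We show that it is open. Each of its points has a neighborhood $J$, which we take to be an interval, on which all the tables are good.

Suppose that $\Omega_{\tau_1}$ is not a disk for some $\tau_1\in J$. Choose $j\ge2$ with $\widehat h_{\tau_1}(j)\ne0$. On a small interval $J'$ about $\tau_1$, rotate the tables by an angle of class $\sC^1$ in $\tau$ so that $\widehat h_\tau(j)>0$. The deformation remains regular, and every axis now has direction in $(\pi/j)\ZZ$. So $J'$ is a finite union of closed sets, on each of which the tables share an axis. The union of their interiors is dense in $J'$.

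On each of these interiors, Proposition \ref{prop:iso} and goodness show that $\partial_\tau h_\tau$ is a first harmonic. It vanishes because the tables are centered. By continuity, $\partial_\tau h_\tau=0$ on $J'$.

Thus the set of $\tau\in J$ for which $\Omega_\tau$ is congruent to a given noncircular table is both open and closed in $J$. Either one such set is all of $J$, or all the tables over $J$ are disks. In the second case they have the same perimeter, by Proposition \ref{prop:iso}. In both cases they are all congruent. \qed

\subsection{Proof of Main Theorem B}

By Proposition \ref{prop:iso}, statement (2) follows from (1). Say that $\tilde h$ is an \emph{$m$-partner} of $h$ if $M_{\tilde h}=M_h$ at all rotation numbers up to $1/m$, and $\dist(h,\tilde h)\ge2/m$. By Proposition \ref{prop:max}, this relation is preserved under uniform limits.

\emph{Finite $r$.} Let $\mathcal K_m\subset\cB^{r-1}(m)$ be the closure of $\cB^r(m)$ in $\sC^{r-1}$. It is compact. Hence the set $Z_m$ of tables in $\cB^r$ having an $m$-partner in $\mathcal K_m$ is closed.

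By Lemma \ref{lem:dense}, any nonempty open set $U\subset\cB^r$ contains a smooth nondegenerate table $h_0$. Apply Corollary \ref{cor:mark} with $r-1$ in place of $r$, with $C_0=m$ and with $\delta=1/m$. We may choose the resulting table $h$ in $U$ and with $\dist(h,h_0)<1/m$. By the triangle inequality, $h\notin Z_m$. So $Z_m$ is nowhere dense, and $\mathcal R=\cB^r\setminus\bigcup_mZ_m$ satisfies (1).

\emph{The case $r=\infty$.} Let $Z_m$ be the set of tables in $\cB^\infty$ having an $m$-partner in $\cB^\infty$. By Proposition \ref{prop:bounds}, the centered partners of a convergent sequence in $Z_m$ have a subsequence converging in $\cB^\infty$. So $Z_m$ is closed.

A nonempty open set $U\subset\cB^\infty$ contains a nondegenerate table $h_0$. For some $r'\ge99$, it also contains all smooth tables in a small $\sC^{r'+1}$-ball about $h_0$. By Proposition \ref{prop:bounds}, the centered partners of these tables lie in a single set $\cB^{r'}(C_0)$. As before, Corollary \ref{cor:mark} gives a table in $U\setminus Z_m$. Again $\mathcal R=\cB^\infty\setminus\bigcup_mZ_m$ satisfies (1). \qed

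\appendix

\section{The functions \texorpdfstring{$a$ and $b$}{a and b}}\label{app:ab}

We prove \eqref{eq:abformula}. First we compute the coefficient $R_1$ in the proof of Proposition \ref{prop:nf} for $\Psi=X$. It is twice the coefficient of $\omega^5$ in
\[
F(X,\Delta/2)=\frac{\rho}8\Delta^2+\frac{\rho'}{24}\Delta^3+\frac{3\rho''-\rho}{384}\Delta^4+\frac{\rho'''-\rho'}{960}\Delta^5+\cdots,
\]
where $\Delta=\mu\omega+\mu'\omega^2/2+\mu''\omega^3/6+\mu'''\omega^4/24+\cdots$. By \eqref{eq:laz}, the $\theta$-derivatives of $\rho$ at $X$ are given by
\begin{gather*}
\frac\rho c=\frac1{\mu^3},\qquad\frac{\rho'}c=-\frac{3\mu'}{\mu^5},\qquad
\frac{\rho''}c=\frac{15\mu'^2}{\mu^7}-\frac{3\mu''}{\mu^6},\\
\frac{\rho'''}c=-\frac{105\mu'^3}{\mu^9}+\frac{48\mu'\mu''}{\mu^8}-\frac{3\mu'''}{\mu^7}.
\end{gather*}
The coefficients of $\omega^5$ in $\Delta^2,\Delta^3,\Delta^4,\Delta^5$ are, respectively,
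\[
\frac{\mu\mu'''}{12}+\frac{\mu'\mu''}6,\qquad\frac{\mu^2\mu''}2+\frac{3\mu\mu'^2}4,\qquad2\mu^3\mu',\qquad\mu^5 .
\]
Hence
\[
\frac{480\,\mu R_1}c=\frac{7\mu'''}\mu-\frac{37\mu'\mu''}{\mu^2}+\frac{30\mu'^3}{\mu^3}-2\mu\mu'
=\Big(\frac{7\mu''}\mu-\frac{15\mu'^2}{\mu^2}-\mu^2\Big)' .
\]
By \eqref{eq:v}, the function $v=v_1$ satisfies
\[
v'=-\frac1{120}\Big(\frac{7\mu''}\mu-\frac{15\mu'^2}{\mu^2}-\mu^2\Big)+\mathrm{const}.
\]
Next, up to $\cO(\omega^4)$,
\[
\Theta=X+\omega^2\Big(\mu v+\frac{\mu'}8\Big),\qquad
\frac2\omega\sin\Phi=\mu+\omega^2\Big((\mu v)'+\frac{\mu''-\mu^3}{24}\Big).
\]
Since $\mu^2n'(X)=u'-u\mu'/\mu$, formula \eqref{eq:ab} holds with
\[
a=v+\frac{\mu'}{8\mu},\qquad
b=v'-\frac{\mu'^2}{8\mu^2}+\frac{\mu''}{24\mu}-\frac{\mu^2}{24}=a'-\frac{\mu''}{12\mu}-\frac{\mu^2}{24}.
\]
Substituting the expression for $v'$ gives \eqref{eq:abformula}.

\section{A uniqueness lemma}\label{app:carlson}

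The following lemma is a variant of the classical theorem of Carlson.

\begin{lemma}\label{lem:carlson}
Let $Z$ be holomorphic for $|\xi|>R$, with $Z(\xi)=\cO(e^{\alpha|\xi|})$ at infinity for every $\alpha>0$. Suppose that, for some $c>0$, $Z(j)=\cO(e^{-2cj})$ as $j\to+\infty$ through the integers. Then $Z\equiv0$.
\end{lemma}

\begin{proof}
We may assume that $c\le1$. Fix an integer $j_0>R+1$. The function
\[
\frac{e^{c\xi}Z(\xi)}{\sin\pi\xi}-\sum_{j\ge j_0}\frac{(-1)^je^{cj}Z(j)}{\pi(\xi-j)}
\]
is holomorphic and of exponential type in the sector $|\arg(\xi-j_0+\frac12)|\le\pi/4$. It is bounded on the sides of the sector, and hence inside by the Phragm\'en--Lindel\"of principle. Multiplying by $\sin\pi\xi$, we get $Z(\xi)=\cO(e^{-c\xi})$ on the positive real axis.

Thus $Z(\xi)Z(-\xi)$ decays exponentially along both real half-axes, and it has exponential type zero. By the Phragm\'en--Lindel\"of principle in the upper and lower halves of $\{|\xi|\ge R+1\}$, it is bounded. It is therefore holomorphic at infinity, where it vanishes to infinite order. So it is identically zero, and so is $Z$.
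\end{proof}

\section{A priori bounds for smooth tables}\label{app:bounds}

Let $\kappa$ be the curvature of a smooth table, and let $\kappa_j$ be its $j$-th derivative in arc length. The Taylor series of Mather's $\beta$-function at $0$ determines the perimeter and the Marvizi--Melrose invariants $\mathcal I_m$, $m\ge1$. So these quantities are determined by the marked length spectrum at small rotation numbers. We use two facts about them.

\begin{itemize}
\item Up to nonzero universal factors \cite{MM,Sor},
\[
\mathcal I_1=\int\kappa^{2/3}\,ds,\qquad
\mathcal I_2=\int\big(9\kappa^{4/3}+8\kappa^{-8/3}\kappa_1^2\big)\,ds .
\]
\item By Vig's structure theorem \cite[Theorem 1.3]{Vig}, for $m\ge2$,
\[
\mathcal I_m=\int\big(c_m\kappa^{-4m/3}\kappa_{m-1}^2+\mathcal Q_m\big)\,ds,\qquad c_m\ne0 .
\]
Here $\mathcal Q_m$ is a universal polynomial in $\kappa^{\pm1/3},\kappa_1,\dots,\kappa_{m-2}$. Each of its monomials contains at most $2m-2$ derivatives in total.
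\end{itemize}

The next statement is the compactness theorem of \cite{Vig}, in a form that keeps track of the number of derivatives.

\begin{proposition}\label{prop:bounds}
For every integer $r\ge3$ and every $C_1$ there is $C_0$ with the following property. Let $h,\tilde h\in\cB^\infty$ have the same marked length spectrum at all small rotation numbers. If $h\in\cB^{r+1}(C_1)$ and $\tilde h$ is centered, then $\tilde h\in\cB^r(C_0)$.
\end{proposition}

\begin{proof}
The common perimeter, its inverse, and $\mathcal I_1,\dots,\mathcal I_r$ are bounded in terms of $r$ and $C_1$. Let $\kappa$ be the curvature of $\tilde h$. By the Cauchy--Schwarz inequality,
\[
\Big(\int\frac{|\kappa_1|}\kappa\,ds\Big)^2\le\int\kappa^{2/3}\,ds\int\kappa^{-8/3}\kappa_1^2\,ds\le C .
\]
Since $\int\kappa\,ds=2\pi$, it follows that $\kappa$ is bounded above and below by positive constants. Then $\mathcal I_2$ bounds $\kappa$ in $H^1$.

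Let $3\le m\le r$, and suppose that $\kappa$ is bounded in $H^{m-2}$. Then $\kappa_j$ is uniformly bounded for $j\le m-3$. The exponent of $\kappa_{m-2}$ in a monomial of $\mathcal Q_m$ is at most $(2m-2)/(m-2)\le4$. Moreover
\[
\int\kappa_{m-2}^4\,ds\le C\|\kappa_{m-2}\|_\infty^2\le C\|\kappa_{m-1}\|_{L^2}.
\]
The bound on $\mathcal I_m$ thus gives $\|\kappa_{m-1}\|_{L^2}^2\le C+C\|\kappa_{m-1}\|_{L^2}$, so $\kappa$ is bounded in $H^{m-1}$.

By induction, $\kappa$ is bounded in $H^{r-1}\subset\sC^{r-2}$. Hence $\tilde\rho$ is bounded in $\sC^{r-2}$ as a function of $\theta$, and the centered solution of $\tilde h+\tilde h''=\tilde\rho$ is bounded in $\sC^r$.
\end{proof}

\end{document}
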